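\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}[1]{\textsf{#1}}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Undecidability of Nash Flows over Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the computation of equilibria in the fluid queueing model. Flow enters a network at a single source at a constant rate, and every particle takes a quickest route to a common sink. The equilibrium arrival times are known to exist and to be unique. It has been open whether they can be computed efficiently.

We answer this question in the negative, without any complexity assumption. It is undecidable whether the last particle arrives before a given deadline. Moreover, no algorithm with primitive recursive running time determines its arrival time up to an additive error of one. Both results hold for acyclic networks with integral data that start without queues.
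\end{abstract}

\section{Introduction.}

The fluid queueing model of Vickrey~\cite{V69} is a standard description of congestion that changes over time. Every edge has a transit time and a capacity, and flow in excess of the capacity waits in a queue. In a \emph{Nash flow over time}, every particle reaches the sink as early as possible, given the queues it meets on its way.

For one source and one sink, these equilibria have a rich structure. Koch and Skutella~\cite{KS11} showed that their derivatives are static flows of a special kind, called thin flows with resetting. Equilibria exist~\cite{CCL15}, and their arrival times are unique and depend continuously on the data~\cite{OSV21}. In contrast, the complexity of computing an equilibrium has remained open. The standard method integrates thin flows one phase after another, and the number of phases can be exponential~\cite{CCO22}. This shows only that a complete description of the equilibrium can be long. It does not exclude an efficient algorithm for a single arrival time, let alone an approximation scheme. We show that neither exists.

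Our construction resembles an idea of Bertschinger, Hoefer and Schmand~\cite{BHS} for flow allocation games. They choose a flow first and construct an equilibrium around it. Flow that a node does not forward is sent to an auxiliary node. Each edge is divided into a senior and a junior part, at a threshold that is read off from the chosen flow. The flow they choose is a social optimum. We choose a flow that encodes the run of a machine. The sink plays the role of the auxiliary node, it collects the surplus through senior and junior edges, and transit times serve as thresholds. The main difficulty is that our thresholds and capacities must be computed without knowing the run.

\subsection{Contribution and outline.}

The \emph{makespan} of an instance is the equilibrium arrival time of its last particle. We prove two results about it (Theorem~\ref{thm:main}).
\begin{enumerate}
\item It is undecidable whether the makespan is smaller than a given integer.
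\item No algorithm with primitive recursive running time computes the makespan up to an additive error of $1$.
\end{enumerate}
The second result excludes polynomial, pseudo-polynomial and exponential running times, as well as towers of exponentials. It also excludes every $(1+\varepsilon)$-approximation scheme whose running time is primitive recursive in the input size and $1/\varepsilon$.

Section~\ref{sec:model} describes the model. In Section~\ref{sec:systems} we introduce \emph{threshold systems}, which are linear systems with switching constraints. We show that Nash flows simulate them exactly, provided that the inverse of the system matrix is diagonally dominant (Theorem~\ref{thm:realize}).

In Section~\ref{sec:programs} we show that such systems can run programs with nested infinite loops in finite time. A single $3\times 3$ matrix provides both a clock that ticks infinitely often and a register that amplifies its input.

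In Section~\ref{sec:hard} one infinite loop simulates a counter machine. If the machine halts after $n$ steps, it leaves a signal of size $729^{-n}$, and otherwise it leaves none. This gives undecidability. A further $k$ nested loops enlarge the signal to at least $729^{-3k}$ whenever $n$ is at most the Ackermann number $A(k,k)$. This gives the lower bound for approximation. Section~\ref{sec:conclude} lists open problems.

\subsection{Related work.}

\paragraph{Equilibria over time.}
Cominetti, Correa and Olver~\cite{CCO22} and Olver, Sering and Vargas Koch~\cite{OSV21} prove that equilibria with constant inflow reach a steady state. Kaiser~\cite{K22} computes thin flows in series-parallel graphs in polynomial time. Our lower bounds hold regardless of how fast a single thin flow can be computed. \textsf{NP}-hardness results are known for different models, such as instantaneous dynamic equilibria~\cite{GH23} and atomic routing games with FIFO queues~\cite{I17}. We are not aware of an earlier hardness result for the arrival times of a single-commodity Nash flow over time.

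\paragraph{Computation by dynamical systems.}
It is classical that iterated piecewise linear maps simulate machines~\cite{KCG94,SS95}, and our encoding of counters is of this kind. Systems with piecewise constant derivatives are universal as well~\cite{AMP95}. The idea of nesting geometrically shrinking runs is due to Asarin and Maler~\cite{AM98}. Trajectories that spiral into a point in finite time are familiar from differential equations with discontinuous right-hand side~\cite{F88}.

The closest result to ours is by Gamarnik and Katz~\cite{GK15}. They show that stability of the Skorokhod problem is undecidable. In our terms, this problem concerns threshold systems without relays. We cannot use their result directly, because our networks realize only a restricted class of matrices. Most of Section~\ref{sec:programs} deals with this restriction.

\section{Nash flows over time.}
\label{sec:model}

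\paragraph{Network model.}
An \emph{instance} $\Gamma$ consists of a directed acyclic graph $G=(V,E)$, possibly with parallel edges, a source $s$ and a sink $t$ reachable from $s$. Each edge has a capacity $\nu_e>0$ and a transit time $\tau_e\ge 0$. Flow enters $s$ at rate $u>0$ during an interval $[0,\varphi]$. All numbers are rational, and the network is initially empty.

A \emph{flow over time} specifies the cumulative inflow $F_e^+(\zeta)$ and outflow $F_e^-(\zeta)$ of every edge up to time $\zeta$. Flow is conserved at all nodes except $t$. The queue
\[ q_e(\zeta)=F_e^+(\zeta)-F_e^-(\zeta+\tau_e) \]
is non-negative. The outflow rate at time $\zeta+\tau_e$ is at most $\nu_e$, with equality if $q_e(\zeta)>0$. A particle entering $e$ at time $\zeta$ leaves at time $\zeta+\tau_e+q_e(\zeta)/\nu_e$, which is non-decreasing in $\zeta$.

\paragraph{Equilibria.}
A flow over time is a \emph{Nash flow} if almost every particle uses a path that reaches $t$ as early as possible.

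\begin{theorem}[\cite{CCL15,OSV21}]
\label{thm:unique}
Every instance has a Nash flow. The earliest arrival time at $t$, as a function of the departure time in $[0,\varphi]$, is the same in all Nash flows.
\end{theorem}

The \emph{makespan} $T(\Gamma)$ is the value of this function at $\varphi$. To determine it, it suffices to exhibit one Nash flow. We use the following form of the thin flow conditions~\cite{KS11,CCL15}, in which particles are indexed by an arbitrary parameter $\theta$. Throughout, $a_+=\max\{a,0\}$.

\begin{proposition}
\label{prop:certificate}
Let $\ell_v:[\theta_0,\theta_1]\to\RR$, $v\in V$, be Lipschitz functions with $\ell_v(\theta_0)=0$ and $\ell_s(\theta_1)=\varphi$, whose derivatives are bounded below by a positive constant. Call $g_e=\ell_w-\ell_v-\tau_e$ the \emph{gap} of $e=(v,w)$. Let $f_e\ge 0$ be measurable functions such that, for almost all $\theta$, they form a static $s$-$t$-flow of value $u\ell_s'$ and
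\[
f_e\le\nu_e\ell_w',\qquad f_e=\nu_e\ell_w'\ \text{ if } g_e>0,\qquad f_e=0\ \text{ if } g_e<0 .
\]
Then $T(\Gamma)=\ell_t(\theta_1)$.
\end{proposition}

\begin{proof}
Define $F_e^+(\ell_v(\theta))=F_e^-(\ell_w(\theta))=\int_{\theta_0}^{\theta}f_e$, and keep both functions constant afterwards. Flow is conserved, and outflow rates respect the capacities. Fix $\theta$ and let $\zeta=\ell_v(\theta)$.

Suppose $g_e(\theta)>0$. Every $\theta'$ with $\zeta+\tau_e<\ell_w(\theta')\le\ell_w(\theta)$ has positive gap. Hence the outflow rate is $\nu_e$ between $\zeta+\tau_e$ and $\ell_w(\theta)$, and $q_e(\zeta)=\nu_eg_e(\theta)$. For $\theta=\theta_1$ this also shows that the final queue drains at full rate. Now suppose $g_e(\theta)\le 0$. Every $\theta'>\theta$ with $\ell_w(\theta')<\zeta+\tau_e$ has negative gap and contributes no outflow, so $q_e(\zeta)=0$.

Thus we have a flow over time, and entering $e$ at time $\ell_v(\theta)$ means leaving it at time $\max\{\ell_v(\theta)+\tau_e,\ell_w(\theta)\}$. By induction along paths, particle $\theta$ cannot reach any node $w$ before $\ell_w(\theta)$. Paths with positive flow attain this bound, since their gaps are non-negative.
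\end{proof}

We call $\ell_v$ the \emph{label} and $\ell_v'$ the \emph{speed} of $v$. In all constructions below, ``compute'' means compute in primitive recursive time. This will be evident, since we use only rational linear algebra and parameters chosen from explicit bounds.

\section{Threshold systems.}
\label{sec:systems}

\subsection{Walls and relays.}

A \emph{threshold system} consists of a rational $n\times n$ matrix $M$, rational vectors $z^0$ and $d$, and a partition of the indices into \emph{walls} and \emph{relays}. A wall has $z_i^0\ge0$. A relay has $z_i^0=0$ and a rational strength $c_i>0$. A \emph{solution} is a pair of Lipschitz functions $y,z:[0,1]\to\RR^n$ with $y(0)=0$ and
\begin{equation}
\label{eq:system}
z(\theta)=z^0+d\,\theta+My(\theta),
\end{equation}
such that almost everywhere
\begin{align*}
&z_i\ge0,\quad y_i'\ge0,\quad y_i'=0\ \text{ if } z_i>0, &&\text{(wall constraint)}\\
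&|y_i'|\le c_i,\quad y_i'=-c_i\sgn z_i\ \text{ if } z_i\ne0. &&\text{(relay constraint)}
\end{align*}
The solution is \emph{$B$-bounded} if all $|z_i|$, $|z_i'|$ and $|y_i'|$ are at most $B$. The matrix $M$ is \emph{admissible} if it has an inverse $N$ with
\[
N_{ii}>\sum_{j\ne i}|N_{ij}|\qquad\text{and}\qquad N_{ii}>\sum_{j\ne i}|N_{ji}|\qquad\text{for all } i .
\]
Admissibility is preserved by direct sums and by sufficiently small perturbations. Apart from the $1\times1$ matrix $(1)$, our basic example is
\begin{equation}
\label{eq:core}
C=\begin{pmatrix}9&8&7\\-7&9&8\\-8&-7&9\end{pmatrix},\qquad
C^{-1}=\frac1{2072}\begin{pmatrix}137&-121&1\\-1&137&-121\\121&-1&137\end{pmatrix}.
\end{equation}
The principal minors of $C$ are $9$, $137$ and $2072$.

\begin{remark}\rm
\label{rem:scaling}
Suppose $M$ is block lower triangular with admissible diagonal blocks. Multiply $y_i$, $z_i$, $z_i^0$, $d_i$ and $c_i$ by $\delta^b$ for all $i$ in block number $b$. This gives an equivalent system, in which block $(b,b')$ of $M$ is multiplied by $\delta^{b-b'}$. For small rational $\delta>0$ the new matrix is admissible.
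\end{remark}

\subsection{Realization by a Nash flow.}

The next theorem turns a threshold system into a network. The network depends on the data of the system, but not on its solution.

\begin{theorem}
\label{thm:realize}
Given a threshold system with admissible matrix, an index $o$ and a number $B$, one can compute an instance $\Gamma$ and rationals $T_0$ and $\kappa>0$ with the following property. If the system has a $B$-bounded solution in which $z_o$ is constant on $[1/2,1]$, then
\[ T(\Gamma)=T_0+\kappa\, z_o(1). \]
\end{theorem}

\begin{proof}
Let $N=M^{-1}$ and define
\[
\rho_i=\sum_{j\ne i}|N_{ij}|,\qquad \gamma_i=\sum_{j\ne i}|N_{ji}|,\qquad m_i=\max\{\rho_i,\gamma_i\},\qquad \mu=\min_i\,(N_{ii}-m_i)>0 .
\]
Choose an integer $J$ with $J-1\ge 8\max_iN_{ii}/\mu$, and let $H=2B+1$. The number $\beta$ will be large in terms of these quantities and the system. Put $\eta_i=c_i/\beta$ for relays and $\eta_i=0$ for walls. We may assume $\eta_i\le\mu/4$.

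\paragraph{Nodes and labels.}
Besides $s$ and $t$, there is a node $(i,\sigma,k)$ for every index $i$, sign $\sigma\in\{-1,1\}$ and layer $k\in\{1,\dots,J\}$. In the \emph{main period} $\theta\in[0,1]$ we prescribe
\[
\ell_{(i,\sigma,k)}(\theta)=(J+k)H+\beta\theta+\sigma z_i(\theta),\qquad \ell_t(\theta)=2\beta(1+\theta).
\]
In the \emph{initial period} $\theta\in[-1,0]$ we put $\ell_v(\theta)=(1+\theta)\ell_v(0)$. For large $\beta$, all these speeds are at least $1$, and $t$ is strictly the fastest node. The label of $s$ is fixed at the end, and $s$ will be strictly the slowest node.

\paragraph{Edges.}
There are six kinds of edges. A capacity is \emph{large} if it exceeds an upper bound on the flow assigned to the edge below.
\begin{itemize}
\item \emph{Supply edges} lead from $s$ to $(i,\sigma,k)$ and have transit time $0$. Their capacity is $(m_i-\gamma_i+\mu/4)/(J-1)$ for $k\ge2$, and $N_{ii}-m_i-\mu/4-\eta_i\ge\mu/2$ for $k=1$.
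\item \emph{Coupling edges} lead from $(i,\sigma,k)$ to $(j,-\sigma\sgn N_{ij},k+1)$, for $k<J$ and $j\ne i$ with $N_{ij}\ne0$. They have transit time $0$ and capacity $|N_{ij}|/(J-1)$.
\item \emph{Chain edges} lead from $(i,\sigma,k)$ to $(i,\sigma,k+1)$ for $k<J$. They have transit time $H$ and large capacity.
\item \emph{Switch edges} lead from $(i,-\sigma,1)$ to $(i,\sigma,2)$ and have transit time $H$. A relay has one for each $\sigma$, with capacity $\eta_i$. A wall has only the one with $\sigma=-1$, with large capacity.
\item \emph{Senior edges} lead from $(i,\sigma,k)$ to $t$ and have transit time $0$.
\item \emph{Junior edges} lead from $(i,\sigma,J)$ to $t$ and have transit time $\ell_t(0)-\ell_{(i,\sigma,J)}(0)$.
\end{itemize}
The graph is acyclic. Supply, coupling and senior edges have positive gap for all $\theta>-1$, and we always assign them the flow $\nu_e\ell_w'$. The capacities of senior and junior edges are determined next.

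\paragraph{The initial period.}
Chain, switch and junior edges have negative gap for $\theta<0$ and carry no flow. The head of a coupling edge is at most $1+2/J$ times as fast as its tail. The coupling edges leaving $(i,\sigma,k)$ have total capacity at most $\rho_i/(J-1)\le\mu/8$. The supply and coupling edges entering it have total capacity $(m_i+\mu/4)/(J-1)$ if $k\ge2$, and at least $\mu/2$ if $k=1$. Since $2\rho_i/J<\mu/4$, every node $(i,\sigma,k)$ has a constant positive surplus. We give its senior edge the capacity that carries exactly this surplus. The surplus depends on the solution only through $z^0$, and it is bounded independently of $\beta$.

\paragraph{The main period.}
The switch edge into $(i,\sigma,2)$ has gap $2\sigma z_i$. For a wall, we assign it the flow $y_i'$. For a relay, we assign it
\[
\eta_i(\beta+\sigma z_i')\ \text{ if } \sigma z_i>0,\qquad (-\sigma y_i')_+\ \text{ if } z_i=0,\qquad 0\ \text{ if } \sigma z_i<0 .
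\]
Recall that $\eta_i\beta=c_i$ for a relay, and that $z_i'=0$ almost everywhere on $\{z_i=0\}$. Hence these flows satisfy the edge conditions of Proposition~\ref{prop:certificate}. In all cases, the net flow that switch edges bring to the nodes $(i,\sigma,1),\dots,(i,\sigma,J)$ is $\sigma(\eta_iz_i'-y_i')$.

Fix $i$ and $\sigma$. Let $S_k(\theta)$ be the total surplus of $(i,\sigma,1),\dots,(i,\sigma,k)$ on supply, coupling, switch and senior edges. The speeds of all nodes in the layers are within $B$ of $\beta$. The capacity bounds above therefore give $S_k\ge 3\beta\mu/8-O(1)$, where the constant is computable and independent of $\beta$. So $S_k>0$ for large $\beta$. Chain edges have gap $0$, and we send $S_k$ along the chain edge that leaves layer $k<J$.

It remains to dispose of $S_J$. The supply and coupling edges into the $J$ nodes have total capacity $N_{ii}-\eta_i$. Let $a$ be the constant total flow on their senior edges. Then
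\begin{align*}
S_J&=(N_{ii}-\eta_i)(\beta+\sigma z_i')-\Big(\beta\rho_i-\sigma\sum_{j\ne i}N_{ij}z_j'\Big)+\sigma(\eta_iz_i'-y_i')-a\\
&=\beta(N_{ii}-\eta_i-\rho_i)+\sigma(Nz'-y')_i-a\\
&=\beta(N_{ii}-\eta_i-\rho_i)+\sigma(Nd)_i-a ,
\end{align*}
by~\eqref{eq:system}. This is a constant that we can compute without knowing the solution. The junior edge has positive gap for $\theta>0$, so with capacity $S_J/(2\beta)$ it carries exactly $S_J$. Flow is now conserved at all nodes other than $s$ and $t$.

\paragraph{Reading the output.}
Let $w=(o,1,1)$, and let $b$ be the capacity of its supply edge. Replace this edge by edges $(s,p)$ and $(p,w)$ through a new node $p$, with transit times $0$ and capacities $2b$ and $b$. Flow is conserved at $p$ if $\ell_p=\ell_w/2$. Add an edge $(p,t)$ with capacity $b/4$ and transit time $25\beta/8-(J+1)H/2$. Its gap is increasing, and in the main period it equals $\frac{3\beta}{2}(\theta-\frac34)-\frac12z_o(\theta)$. For large $\beta$ the gap reaches zero at
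\[ \theta_a=\frac34+\frac{z_o(1)}{3\beta}\in\Big(\frac{11}{16},\frac{13}{16}\Big). \]
From then on we give $p$ the speed $3\beta/4$. Its outgoing edges carry $b\beta$ and $b\beta/2$, which matches its inflow, and all three edges at $p$ have positive gap. No other node is affected.

Let $m(\theta)$ be the integral from $-1$ to $\theta$ of the flow into $t$. For $\theta\ge\theta_a$ we have
\[ m(\theta)=m(0)+F\theta+\frac{b\beta}{2}(\theta-\theta_a), \]
where $m(0)$ and $F>0$ are known constants. Put $\ell_s=m/u$, with $u$ so large that $s$ is strictly the slowest node. Let $\varphi=(m(0)+7F/8+b\beta/16)/u$. Then $\ell_s(\theta_1)=\varphi$ for
\[ \theta_1=\frac78+\frac{b\beta}{2F+b\beta}\Big(\theta_a-\frac34\Big)\in(\theta_a,1). \]
Proposition~\ref{prop:certificate}, applied on $[-1,\theta_1]$, yields
\[ T(\Gamma)=2\beta(1+\theta_1)=\frac{15\beta}{4}+\frac{2b\beta}{3(2F+b\beta)}\,z_o(1). \qedhere \]
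\end{proof}

\section{Programs in threshold systems.}
\label{sec:programs}

We build a threshold system and a solution block by block. A function on $[0,1]$ is \emph{available} if it is a rational affine function of $\theta$ and of the coordinates of $y$ constructed so far. A new block has the form $z=w+M'y$, where the entries of the \emph{input} $w$ are available. The resulting matrix is block lower triangular, as in Remark~\ref{rem:scaling}. From now on, let $\lambda=3^{-6}=1/729$.

\subsection{Clocks.}

Consider a countable family $\mathcal I$ of closed subintervals of $[0,1]$ with disjoint interiors. Its \emph{occupation time} $\omega(\theta)$ is the measure of $[0,\theta]\cap\bigcup\mathcal I$. We call $\mathcal I$ \emph{generated} if $\omega$ is available and there is an available function $\alpha\ge\omega$ that has the constant value $\omega(b)$ on each $[a,b]\in\mathcal I$. Intuitively, $\alpha$ announces the length of an interval before it begins. The family $\{[0,1]\}$ is generated, with $\omega=\theta$ and $\alpha=1$.

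\begin{proposition}
\label{prop:split}
Let $\mathcal I$ be generated, and let $0\le p<p'\le1$ be rational. After adding at most two walls, each with matrix $(1)$, the family of all intervals $[a+p|I|,\,a+p'|I|]$ with $I=[a,b]\in\mathcal I$ is generated.
\end{proposition}

\begin{proof}
Let $y_c$ be the occupation time of the intervals $[a+c|I|,b]$. The functions $y_0=\omega$ and $y_1=0$ are available. For $0<c<1$ consider $z=c\alpha-\omega+y_c$. Outside the interiors of the intervals of $\mathcal I$ we have $z=c(\alpha-\omega)\ge0$. Within $I$, the function $z$ falls from $c|I|$ to $0$ while $y_c$ is constant, and then it stays at $0$. So $(y_c,z)$ satisfies the wall constraint. The new family has occupation time $y_p-y_{p'}$ and is announced by $(p'-p)\alpha$.
\end{proof}

For loops we need an infinite subdivision. Cut each $I\in\mathcal I$ into three parts of equal length $l=|I|/3$. Cut the middle part into consecutive intervals $U_1,W_1,U_2,W_2,\dots$ with
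\begin{equation}
\label{eq:zeno}
|W_j|=26\lambda^jl,\qquad |U_j|=27\,|W_j| .
\end{equation}
These lengths sum to $l$.

\begin{proposition}
\label{prop:zeno}
Let $\mathcal I$ be generated. After adding walls with matrix $(1)$ and a block of three relays with matrix $C$, the family of all $W_j$ is generated, and the occupation time of all $U_j$ is available.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:split}, we can make the occupation times $\omega_1$ and $\omega_2$ of the first and middle thirds available. Let $v=(16,12,0)^\top$. We add three relays of strength $1$ with
\[ z=\big(v+C(1,1,0)^\top\big)\,\omega_1+Cy . \]
On a first third, take $y'=(-1,-1,0)^\top$. Then $z$ moves from $0$ to $lv$, and the relay constraints hold.

On a middle third we have to solve $z'=-C\sgn z$. With sign vector $\one=(1,1,1)^\top$ we get $z'=(-24,-10,6)^\top$. After time $2l/3$ this leads from $lv$ to $\frac l3(0,16,12)^\top$, and all coordinates are positive in between. The end point is $\frac l3Qv$, where $Q(a,b,c)=(-c,a,b)$. The map $Q$ commutes with $\sgn$ and with $C=9I-7Q-8Q^2$. Hence we can repeat the argument. Phase $r=0,1,\dots$ starts at $3^{-r}lQ^rv$, has sign vector $Q^r\one$, and lasts $2l/3^{r+1}$. The phases fill the middle third, and $z$ tends to $0$. At all remaining times we take $y'=0$, so that $z=0$.

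The last entry of $Q^r\one$ is $1$ for $r\equiv0,1,2$ and $-1$ for $r\equiv3,4,5$ modulo $6$. The groups of three phases are exactly the intervals in~\eqref{eq:zeno}. Thus $y_3'$ is $-1$ on the $U_j$, is $1$ on the $W_j$, and is $0$ elsewhere. The two occupation times are $\omega_U=(\omega_2-y_3)/2$ and $\omega_W=(\omega_2+y_3)/2$. The intervals $W_j$ are announced by $\omega_U/27$.
\end{proof}

\subsection{Wall programs.}

\paragraph{Syntax and semantics.}
A \emph{program} is a finite non-empty sequence of \emph{statements}. A statement is either an instruction or $\op{loop}(P)$, where the \emph{body} $P$ is a program. A program is executed at a \emph{scale} $h>0$ by executing its statements in order at scale $h$. To execute $\op{loop}(P)$ at scale $h$, we execute $P$ at the scales $\lambda h,\lambda^2h,\dots$ and pass to the limit of the states reached after these \emph{rounds}. The main program has scale $1$.

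A \emph{wall program} has a rational matrix $M$ and acts on a state $x\in\RR^n$, which is initially $0$. It has two kinds of instructions.
\begin{itemize}
\item $\op{reset}(S)$ changes the coordinates $x_S$ so that $(Mx)_S=0$. All principal minors of $M_{SS}$ must be positive.
\item $\op{push}(i,c)$, with $c$ rational and $M_{ii}>0$, increases $x_i$ by $(ch-(Mx)_i)_+/M_{ii}$.
\end{itemize}

\paragraph{Safety.}
Consider the execution of a statement. Among the loop bodies that enclose it, take the innermost one that contains, at any depth, an instruction on $i$. Let $h_i$ be its current scale, and let $h_i=1$ if there is no such body. Every $h_i$ is at least the scale of the statement. The run is \emph{$K$-safe} if all loops converge, all constants satisfy $|c|\le K$, and
\begin{enumerate}
\item[(W1)] $(Mx)_i\ge-Kh_i$ for all $i$, at the beginning and the end of every statement;
\item[(W2)] $(Mx)_i\le Kh$ for all $i\in S$, at the beginning of every $\op{reset}(S)$ at scale $h$.
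\end{enumerate}

\begin{proposition}
\label{prop:walls}
Given a wall program and $K$, one can compute a number $B$ and a block lower triangular threshold system, whose last diagonal block is $M$ and whose other diagonal blocks are $(1)$ or $C$, such that the following holds. If the run is $K$-safe and ends in $x^*$, then there is a $B$-bounded solution whose last block satisfies $z=K\one+Mx^*$ on $[1/2,1]$.
\end{proposition}

\begin{proof}
The last block consists of walls and reads $z=w+My$. We first describe the schedule, then the input $w$ and the solution.

\paragraph{Schedule.}
The main program gets the interval $[0,1/2]$, and $w$ and $y$ are constant afterwards. The interval of a program is split equally among its statements. The interval of an instruction is split into a fixed number of equal \emph{slots}. The interval of a loop is split as in~\eqref{eq:zeno}. Round $j$ gets $W_j$, while the first third, the intervals $U_j$ and the last third are slots.

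The \emph{type} of a slot is its position in the program text, where all $U_j$ of one loop have the same type. There are finitely many types. The length of a slot is its scale times a constant that depends only on its type; here $U_j$ has the scale of round $j$. By Propositions~\ref{prop:split} and~\ref{prop:zeno}, the occupation time of every type can be made available.

In each slot, $w$ will be linear, and its increment will be the scale times a vector that depends only on the type. Thus its slope depends only on the type. The slots cover $[0,1/2]$ up to a countable set, so $w$ is available.

\paragraph{Invariant.}
At the beginning and the end of every statement we maintain
\begin{equation}
\label{eq:invariant}
y=\bar y+x,\qquad w_i=Kh_i-(M\bar y)_i\quad\text{for all } i,
\end{equation}
where the offset $\bar y$ does not depend on the state. Initially $\bar y=0$ and $w=K\one$. Under~\eqref{eq:invariant} we have $z_i=Kh_i+(Mx)_i$, which is non-negative by (W1).

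We use two kinds of slots. In a \emph{shift}, $w$ moves linearly and $y$ is constant. The wall constraints hold throughout a shift if $z\ge0$ at both ends.

In a \emph{stroke}, we are given a set $S'$ with $z_{S'}=0$, a wall $i\notin S'$ and a constant $a\ge0$. Let $T=S'\cup\{i\}$, and suppose $M_{TT}$ has positive principal minors. The wall constraints are invariant under rescaling time, so we describe the slot as if it had length $h$. Define the vectors
\[ p=b\,\one_{S'},\qquad \tilde p=p+aM_{TT}^{-1}e_i, \]
extended by zero outside $T$. The $i$-th entry of $M_{TT}^{-1}e_i$ is a ratio of principal minors and hence positive. So we can choose $b\ge0$ with $\tilde p\ge0$. Put $w_T'=-(Mp)_T-ae_i$. For $j\notin T$, choose a constant slope $w_j'$ that is at least $-(Mp)_j$ and $-(M\tilde p)_j$. Let $y'=p$ while $z_i>0$, and $y'=\tilde p$ afterwards. Then $z_{S'}$ stays $0$, and $z_i$ falls at rate $a$ until it reaches $0$, where it stays. The other coordinates of $z$ do not decrease, and they grow by at most a computable multiple of $h$. All wall constraints hold.

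\paragraph{Instructions.}
For $\op{push}(i,c)$ we use one stroke with $S'=\emptyset$ and $a=K+c$. It starts with $z_i=Kh+(Mx)_i$. Hence $y_i$ grows by
\[ \big((K+c)h-z_i\big)_+/M_{ii}=\big(ch-(Mx)_i\big)_+/M_{ii}, \]
as required. A shift returns $w$ to its previous value and restores~\eqref{eq:invariant}.

For $\op{reset}(S)$ we use one stroke for each $i\in S$, with $S'$ the set of walls treated before. At the beginning $z_i\le2Kh$ for all $i\in S$, by (W2). So we can choose the constants $a$ one after another, independently of the state, such that each stroke brings its $z_i$ to $0$. In the end $z_S=0$, only $y_S$ has changed, and $w_S$ has changed by $-hv$ for a fixed vector $v$. The change of $y_S$ is therefore
\[ hM_{SS}^{-1}(v-K\one)-M_{SS}^{-1}(Mx)_S . \]
The second term is the change of $x_S$ that the instruction prescribes. We add the first term to $\bar y_S$, and a shift restores~\eqref{eq:invariant}.

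\paragraph{Loops.}
We use induction on the nesting depth. Nothing moves in the first third. The slot $U_j$ is a shift that lowers $w_i$ by $K(\lambda^{j-1}-\lambda^j)h$ for all $i$ that occur in the body. This establishes~\eqref{eq:invariant} for the beginning of round $j$, which is then executed in $W_j$.

The derivatives $w'$ and $y'$ take values in a finite list that we can compute. So $w$ and $y$ converge at the end of the middle third, and $z\ge0$ in the limit. Since $x$ converges, so does $\bar y$. The last third is a shift that raises the same coordinates $w_i$ by $Kh$. This restores~\eqref{eq:invariant}.

The same finite list, together with the slopes of the clocks, yields $B$.
\end{proof}

\subsection{Registers.}

To keep $M$ admissible, we couple different parts of the state only weakly. We compensate for this with the matrix $C$, on which repeated resets, that is, Gauss--Seidel steps, diverge.

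A \emph{register program} acts on finitely many real registers, which are initially $0$. Each is a \emph{linear register} or a \emph{max register}. Each register $R$ has a fixed rational linear form $L_R$ in the other registers. The form of a max register involves linear registers only. The instructions are:
\begin{itemize}
\item $\op{load}(R)$ sets a linear register to $L_R$. It requires $R=0$.
\item $\op{raise}(R,c)$ sets a max register to $\max\{R,\,L_R+ch\}$.
\item $\op{clear}(R)$ sets any register to $0$. It requires $L_R=0$.
\end{itemize}
Loops and the scales $h_R$ are defined as before. The run is \emph{$K$-safe} if all requirements are met, all loops converge, and
\begin{enumerate}
\item[(R1)] at the beginning and the end of every statement, $|R|,|L_R|\le Kh_R$ for all linear registers, and $L_R-R\le Kh_R$ for all max registers;
\item[(R2)] $|R|\le Kh$ whenever a max register is cleared at scale $h$.
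\end{enumerate}

\begin{theorem}
\label{thm:registers}
Given a register program, a linear register $Z$ and a number $K$, one can compute an instance $\Gamma$ and rationals $T_1$ and $\kappa_1>0$ such that the following holds. If the run is $K$-safe and ends with $Z=Z^*$, then $T(\Gamma)=T_1-\kappa_1Z^*$.
\end{theorem}

\begin{proof}
Consider the equations $Cx=e_1$. Start from $x=0$, and repeatedly solve equation $i$ for $x_i$, in the cyclic order $i=1,2,3$. The updates are
\[ x_1:=\frac{1-8x_2-7x_3}{9},\qquad x_2:=\frac{7x_1-8x_3}{9},\qquad x_3:=\frac{8x_1+7x_2}{9}. \]
The successive increments are $a_1,a_2,a_3,-a_4,-a_5,-a_6,a_7,\dots$, where $a_0=0$, $a_1=1/9$ and $a_k=(7a_{k-1}+8a_{k-2})/9$. They grow exponentially. Hence, for any rational $\varepsilon\in(0,1)$, we can compute a number $m$ of sweeps after which the vector $x=v$ has first entry $g$ with $|g|\ge\varepsilon^{-2}$.

We add a max register $O$ with $L_O=Z$, on which no instruction acts. This preserves safety. We then translate the program into a wall program.

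A max register $R$ becomes one wall $i$. Its value is $R=x_i/\varepsilon$, and row $i$ of $M$ is defined by
\[ (Mx)_i=x_i-\varepsilon L_R . \]
Then $\op{raise}(R,c)$ is $\op{push}(i,\varepsilon c)$, and $\op{clear}(R)$ is $\op{reset}(\{i\})$.

A linear register $R$ becomes a set $S$ of three walls. Its value is the first coordinate of $x_S$, and
\[ (Mx)_S=Cx_S-(L_R/g)\,e_1 . \]
Between register instructions we maintain $x_S=(R/g)v$. We translate $\op{clear}(R)$ into $\op{reset}(S)$, which gives $x_S=0$ because $L_R=0$. We translate $\op{load}(R)$ into $m$ sweeps of single resets. They start from $x_S=0$ and end in $x_S=(L_R/g)v$, so that $R=L_R$.

The matrix $M$ is a direct sum of copies of $(1)$ and $C$, plus a matrix whose entries are at most $\varepsilon$ times the largest coefficient of the forms in absolute value. Its dimension does not depend on $\varepsilon$. We fix $\varepsilon$ so small that $M$ is admissible.

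Conditions (R1) and (R2) imply (W1) and (W2), with a larger constant, at the boundaries of the original statements. During a load at scale $h$, the state changes by at most a computable multiple of $|L_R|\le Kh$. Since $h\le h_i$ for all $i$, the wall program is $K'$-safe for a computable $K'$.

Proposition~\ref{prop:walls} now gives a system in which the wall $o$ of register $O$ has $z_o=K'-\varepsilon Z^*$ on $[1/2,1]$. We rescale it as in Remark~\ref{rem:scaling} and apply Theorem~\ref{thm:realize}.
\end{proof}

\section{Computation of the makespan.}
\label{sec:hard}

\subsection{Two subroutines.}

We store data in linear registers, called \emph{variables}. Every occurrence of a subroutine in the program text has its own auxiliary registers, which are $0$ whenever it is not running. It writes to a variable through one of these, its \emph{output register}. The form of a variable is the sum of all its output registers.

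\paragraph{Assignment.}
Let $X$ be a vector of variables. Let $\Psi(X,h)$ be built from $X$ and $h$ by rational linear combinations and the operation $(\cdot)_+$. We implement $X:=\Psi(X,h)$ as follows.

Using $a=a_+-(-a)_+$ and $h=h_+$, arrange the computation in layers $X_1,\dots,X_{2r}$ with $r\ge1$, each of which reads only the preceding one, where $X_0=X$. Odd layers consist of max registers that compute terms $(L_R+ch)_+$. Even layers consist of linear registers, and $X_{2r}$ contains the output registers. For $j=1,\dots,2r$, raise or load layer $j$ and then clear layer $j-1$. Finally, load $X$ and clear $X_{2r}$. Each layer is $0$ before it is filled. It is cleared when its predecessor in the cyclic order is $0$. Thus all requirements are met.

\paragraph{Supremum.}
Let $Y$ and $Z$ be variables, possibly equal, and let $P$ be a program that contains an assignment to $Y$. Take a max register $\Lambda$ with form $Y$, and an output register $\Lambda'$ for $Z$ with form $\Lambda$. We write $Z:=\sup(Y;P)$ for
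\[
\op{loop}\big(P;\ \op{raise}(\Lambda,0)\big);\quad \op{load}(\Lambda');\quad \op{clear}(\Lambda);\quad \op{load}(Z);\quad \op{clear}(\Lambda').
\]
Suppose that $Y\ge0$ after every round and that $Y=Z=0$ in the limit. Then all requirements are met, and $Z$ receives the supremum of the values of $Y$ after the rounds.

\paragraph{Safety.}
The programs below consist of these two subroutines. In them, every variable $R$ lies in $[0,h_R/\lambda]$ at the boundaries of all statements, and it is at most the current scale after it has been written. We check that this implies $K$-safety for a computable $K$.

Variables that are written in a loop tend to $0$, and the register $\Lambda$ of the loop is monotone and bounded. All other registers have the same value after every round. So loops converge.

While an assignment runs at scale $h$, its registers and their forms are $O(h)$. While it does not run, its registers are $0$, and only its first layer can have a non-zero form. For a register $R$ of this layer, the form is $O(h_X)$. Moreover $h_X\le h_R$, because every loop body with an instruction on $R$ has one on $X$. The same argument bounds $L_\Lambda-\Lambda$, since $\Lambda\ge0$.

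During a supremum at scale $h$, both $\Lambda$ and $\Lambda'$ lie in $[0,h]$, and $h_{\Lambda'}=h$ because $\Lambda'$ does not occur in the loop. The register $\Lambda$ is cleared only at this scale. Finally, the form of a variable is non-zero only while a subroutine writes to it, and then it is at most the current scale. This proves (R1) and (R2).

\subsection{Simulation and amplification.}

A \emph{counter machine}~\cite{M67} has finitely many states and counters, and a given initial configuration. In each state it either increments a counter, or it tests a counter for zero, branches, and decrements the counter if it is positive. There is one halting state, which is not the initial state and is never left.

\begin{proposition}
\label{prop:machine}
For every counter machine one can compute a program that, at scale $1$, ends with $Z=\lambda^n$ if the machine halts after exactly $n$ steps, and with $Z=0$ if it never halts.
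\end{proposition}

\begin{proof}
Encode a configuration by a vector $\xi$ with entries in $[0,1]$. It has an indicator $b_q$ for each state $q$, and an entry $a=2^{-c}$ for each counter with value $c$. The indicator of $c=0$ is $e=(2a-1)_+$. An incrementing state $q$ changes $a$ by $-b_qa/2$. A testing state changes it by $b_q(a-e)$. The new state indicators are sums of terms $b_q$, $b_qe$ and $b_q(1-e)$. The product of a bit $b$ and a number $r\in[0,1]$ is $(r+b-1)_+$. Hence one step is a map $\Phi$ built from affine maps and $(\cdot)_+$.

Let $\xi_j$ be the configuration after $j$ steps. Let $Y$ be the coordinate of $X$ that belongs to the halting state. The program is
\[ X:=h\,\xi_0;\qquad Z:=\sup\big(Y;\ X:=h\,\Phi(\lambda X/h)\big). \]
The inner assignment has the permitted form, since it arises from $\Phi$ by multiplying the argument by $\lambda$ and all additive constants by $h$. After round $j$ we have $X=\lambda^j\xi_j$. So $Y=\lambda^j$ if the machine has halted within $j$ steps, and $Y=0$ otherwise.
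\end{proof}

The signal $\lambda^n$ can be extremely small. We enlarge it with the programs
\[
P_0:\quad Z:=\min\{Z/\lambda,\,h\},\qquad\qquad P_k:\quad Z:=\sup\big(Z;\ (P_0;P_{k-1})\big)\quad(k\ge1).
\]
Here $P_0$ is an assignment, because $\min\{Z/\lambda,h\}=h-(h-Z/\lambda)_+$. Recall that the Ackermann function satisfies $A(0,m)=m+1$, and that $A(k,m)$ is obtained by applying $A(k-1,\cdot)$ exactly $m+1$ times to $1$.

\begin{proposition}
\label{prop:amplify}
Suppose $P_k$ is started at scale $h$ with $0\le Z\le h$. Then it ends with $0\le Z\le h$. If it starts with $Z=0$, it ends with $Z=0$. If it starts with $Z\ge\lambda^{A(k,m)+2k}h$ for an integer $m\ge0$, it ends with $Z\ge\lambda^{m+2k}h$.
\end{proposition}

\begin{proof}
All claims are immediate for $k=0$. Let $k\ge1$, and let $h_j=\lambda^jh$. In round $j$, the program $P_0$ brings $Z$ into $[0,h_j]$, and $P_{k-1}$ keeps it there by induction. Both preserve the value $0$. This proves the first two claims, as well as the bounds needed for safety.

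For the third claim, put $r_{m+1}=1$ and $r_{j-1}=A(k-1,r_j)$, so that $r_0=A(k,m)$. Suppose $Z\ge\lambda^{r_{j-1}+2k}h_{j-1}$ before round $j\le m+1$. This holds for $j=1$. After $P_0$ we have
\[ Z\ge\lambda^{r_{j-1}+2k-2}h_j=\lambda^{A(k-1,r_j)+2(k-1)}h_j . \]
By induction on $k$, the round ends with $Z\ge\lambda^{r_j+2k-2}h_j$. In particular, the assumption holds for the next round. After round $m+1$ we have $Z\ge\lambda^{2k-1}h_{m+1}=\lambda^{m+2k}h$, and the supremum is at least this value.
\end{proof}

\subsection{The lower bounds.}

\begin{theorem}
\label{thm:main}
The following statements hold for acyclic instances with integral data.
\begin{enumerate}
\item Given $\Gamma$ and an integer $D$, it is undecidable whether $T(\Gamma)<D$.
\item No algorithm with primitive recursive running time computes, for every $\Gamma$, a number that differs from $T(\Gamma)$ by at most $1$.
\end{enumerate}
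\end{theorem}

\begin{proof}
Given a counter machine $\mathcal M$ and an integer $k\ge0$, take the program of Proposition~\ref{prop:machine} followed by $P_k$. Its run is $K$-safe for a computable $K$. Let $Z^*$ be the final value of $Z$. By Proposition~\ref{prop:amplify}, $Z^*=0$ if $\mathcal M$ never halts. If $\mathcal M$ halts, then $Z^*>0$, because $A(k,m)$ is unbounded in $m$. If it halts within $A(k,k)$ steps, then $Z^*\ge\lambda^{3k}$.

Theorem~\ref{thm:registers} gives an instance with makespan $T_1-\kappa_1Z^*$. Multiplying $u$ and all capacities by a common factor does not change the makespan. Multiplying $\varphi$ and all transit times by a common factor multiplies the makespan by this factor. Hence we can compute an instance $\Gamma$ with integral data and an integer $D$ such that
\[
\begin{array}{ll}
T(\Gamma)=D & \text{if $\mathcal M$ never halts,}\\
T(\Gamma)<D & \text{if $\mathcal M$ halts,}\\
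T(\Gamma)\le D-3 & \text{if $\mathcal M$ halts within $A(k,k)$ steps.}
\end{array}
\]
The first statement follows, since halting of counter machines is undecidable~\cite{M67}.

Suppose there is an algorithm as in the second statement. By comparing its output with $D-3/2$, we obtain a test with primitive recursive running time. It accepts $(\mathcal M,k)$ if $\mathcal M$ halts within $A(k,k)$ steps, and it rejects if $\mathcal M$ never halts.

By the recursion theorem, there are machines $\mathcal M_k$ that differ only in the initial value $k$ of one counter and behave as follows. The machine $\mathcal M_k$ runs the test on $(\mathcal M_k,k)$. It halts if the test rejects, and it runs forever otherwise. Counter machines simulate Turing machines with primitive recursive overhead. So if $\mathcal M_k$ halts, its number of steps is bounded by a fixed primitive recursive function of $k$. For large $k$ this is less than $A(k,k)$. For such $k$ the test can neither accept nor reject, a contradiction.
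\end{proof}

\begin{remark}\rm
The second statement also holds for unary input, since converting the numbers takes only exponential time. Moreover, our instances satisfy $T(\Gamma)\le D$. A $(1+\varepsilon)$-approximation with $\varepsilon=1/D$ therefore has additive error at most $1$. So no approximation scheme runs in time primitive recursive in the input size and $1/\varepsilon$.
\end{remark}

\section{Conclusions.}
\label{sec:conclude}

Nash flows over time with one source, one sink and constant inflow can carry out arbitrary computations. As a result, comparing an equilibrium arrival time with a deadline is undecidable, and approximating it is not primitive recursive. Existence, uniqueness and continuity of arrival times therefore do not lead to an efficient algorithm. Any such algorithm has to restrict the networks or relax the notion of a solution.

Several questions remain open. Our relative gap shrinks with the instance, so we do not exclude an efficient $(1+\varepsilon)$-approximation for a fixed $\varepsilon$. Our networks rely on exact cancellations, and it would be interesting to understand the complexity under random perturbations of the data. Finally, it is natural to ask for which classes of graphs the deadline problem is decidable.

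\begin{thebibliography}{99}

\bibitem{AM98} E.~Asarin and O.~Maler. Achilles and the tortoise climbing up the arithmetical hierarchy. \emph{J. Comput. Syst. Sci.}, 57(3), 1998.

\bibitem{AMP95} E.~Asarin, O.~Maler, and A.~Pnueli. Reachability analysis of dynamical systems having piecewise-constant derivatives. \emph{Theoret. Comput. Sci.}, 138(1), 1995.

\bibitem{BHS} N.~Bertschinger, M.~Hoefer, and D.~Schmand. Flow allocation games. arXiv, 2019. Extended abstract: Strategic payments in financial networks, \emph{ITCS}, 2020.

\bibitem{CCL15} R.~Cominetti, J.~Correa, and O.~Larr\'e. Dynamic equilibria in fluid queueing networks. \emph{Oper. Res.}, 63(1), 2015.

\bibitem{CCO22} R.~Cominetti, J.~Correa, and N.~Olver. Long-term behavior of dynamic equilibria in fluid queuing networks. \emph{Oper. Res.}, 70(1), 2022.

\bibitem{F88} A.~F. Filippov. \emph{Differential Equations with Discontinuous Righthand Sides}. Kluwer, 1988.

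\bibitem{GK15} D.~Gamarnik and D.~Katz. The stability of the deterministic Skorokhod problem is undecidable. \emph{Queueing Syst.}, 79, 2015.

\bibitem{GH23} L.~Graf and T.~Harks. A finite time combinatorial algorithm for instantaneous dynamic equilibrium flows. \emph{Math. Program.}, 197, 2023.

\bibitem{I17} A.~Ismaili. Routing games over time with FIFO policy. arXiv:1709.09484, 2017.

\bibitem{K22} M.~Kaiser. Computation of dynamic equilibria in series-parallel networks. \emph{Math. Oper. Res.}, 47(1), 2022.

\bibitem{KS11} R.~Koch and M.~Skutella. Nash equilibria and the price of anarchy for flows over time. \emph{Theory Comput. Syst.}, 49(1), 2011.

\bibitem{KCG94} P.~Koiran, M.~Cosnard, and M.~Garzon. Computability with low-dimensional dynamical systems. \emph{Theoret. Comput. Sci.}, 132, 1994.

\bibitem{M67} M.~Minsky. \emph{Computation: Finite and Infinite Machines}. Prentice-Hall, 1967.

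\bibitem{OSV21} N.~Olver, L.~Sering, and L.~Vargas Koch. Continuity, uniqueness and long-term behavior of Nash flows over time. \emph{FOCS}, 2021. arXiv:2111.06877.

\bibitem{SS95} H.~Siegelmann and E.~Sontag. On the computational power of neural nets. \emph{J. Comput. Syst. Sci.}, 50(1), 1995.

\bibitem{V69} W.~Vickrey. Congestion theory and transport investment. \emph{Amer. Econ. Rev.}, 59(2), 1969.

\end{thebibliography}

\end{document}
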